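\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\EE{\mathbb E}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\TV{\mathrm{TV}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\erf}{erf}

\begin{document}
\title{Cutoff and time-dependent product-form distributions for zero-range processes with nonlinear rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The symmetric zero-range process on the discrete torus has a product-form stationary distribution, and the orders of its spectral gap and log-Sobolev constant have long been known. We ask whether it exhibits cutoff, that is, whether its distance to equilibrium falls abruptly from one to zero. We prove that it does, in every dimension and under the standard hypotheses on the rates, which need not be monotone. We find the worst-case mixing time up to an additive $o(1)$ in diffusive units, and show that the cutoff profile is Gaussian. The reason is that during the cutoff window the distribution is, up to vanishing relative entropy, a time-dependent product form whose parameter evolves linearly.
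\end{abstract}

\section{Introduction}

The zero-range process is a basic model of nonlinear diffusion, and also describes closed queueing networks and spatially extended chemical systems. Particles occupy the sites of a graph, and a site holding $k$ particles sends one to each neighbor at rate $g(k)$. On the torus $(\Z/N\Z)^d$, with time accelerated by $N^2$, the particle density approximately solves an equation $\partial_tu=\Delta\sigma(u)$, which is nonlinear unless $g$ is linear \cite{GPV,KL}. Landim, Sethuraman, and Varadhan showed that the spectral gap is of order one in these units \cite{LSV}. Dai Pra and Posta proved the same for the log-Sobolev constant \cite{DPP}, which bounds the mixing time by an unspecified multiple of $\log N$.

Sharp mixing times are known in two related settings. On the complete graph, cutoff was proved for several classes of zero-range processes in \cite{MS,HS2,Tran}. For diffusive conservative systems, Lacoin, building on work of Wilson \cite{Wilson}, proved cutoff for simple exclusion on the segment and found the profile on the circle \cite{Lac1,Lac2}. Exclusion with reservoirs is treated in \cite{GJMM,Salez}, exclusion in higher dimensions in the preprint \cite{Chen}, and binomial splitting in \cite{QS}. In each of these diffusive models the mean density obeys a closed linear equation.

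When the diffusion is nonlinear, there is no such equation. To locate the mixing time one must follow the density until its deviation from equilibrium has shrunk to $N^{-d/2}$, which takes a time of order $\log N$. Quantitative hydrodynamic limits do not reach this far. The time-uniform errors in \cite{MMM} are $N^{-1/6+\varepsilon}$ for $d=1$ and logarithmic for $d=2$, while the fluctuation theorems of \cite{JM,LS} concern exclusion processes on bounded time intervals with $d\le3$.

Our question is the following. Let $d_N(t)$ be the total variation distance to equilibrium at time $t$, maximized over initial states with a given number of particles, proportional to $N^d$. Are there times $t_N$ such that
\begin{equation}\label{eq:cutoff}
d_N((1-\varepsilon)t_N)\to1\quad\text{and}\quad d_N((1+\varepsilon)t_N)\to0\qquad\text{for all }\varepsilon\in(0,1)?
\end{equation}
If so, what is the distribution of the process near time $t_N$? As far as we know, \eqref{eq:cutoff} has been open for the nonlinear rates of \cite{LSV,DPP} in every dimension, including $d=1$. Theorem \ref{thm:main} answers both questions for all of these rates and all $d$.

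Our result parallels one of Anderson, Schnoerr, and Yuan \cite{ASY}. They insert a time-dependent product of Poissons into the master equation of a reaction network, and find that only the higher order complexes leave a remainder. When these are balanced, the product form persists and its parameter evolves linearly. In our setting exact balance fails, but we show that it holds approximately, with a \emph{relative} error that is integrable in time. Comparison with time-dependent product measures is also the basis of Yau's relative entropy method \cite{Yau}, which was used to obtain a cutoff profile in \cite{GJMM}. Our main new estimate is a log-Sobolev inequality with the asymptotically exact constant, valid for distributions of nearly flat density. Its proof combines the two-scale decomposition of entropy \cite{LY,GOVW} with Hermon and Salez's reduction of the zero-range Dirichlet form to that of one particle \cite{HS1}.

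Section \ref{sec:model} introduces the stochastic and deterministic models. Section \ref{sec:results} gives the motivating calculation, and then states and proves the theorem. Section \ref{sec:examples} contains examples. The technical lemmas are proved in the appendices.

\section{Mathematical model}\label{sec:model}

\begin{definition}\label{def:g}
A function $g:\Z_{\ge0}\to\R_{\ge0}$ that vanishes exactly at $0$ is \emph{admissible} if
\begin{enumerate}[(i)]
\item $\sup_k|g(k+1)-g(k)|<\infty$;
\item there are $k_0\ge1$ and $a_0>0$ such that $g(k)-g(j)\ge a_0$ whenever $k\ge j+k_0$.
\end{enumerate}
\end{definition}

These are the hypotheses of \cite{LSV,DPP}. Fix an admissible $g$, a dimension $d\ge1$, and a density $\rho>0$. Put $\T_N=(\Z/N\Z)^d$ and $V=N^d$, and let the number of particles $n=n(N)$ satisfy $\rho_N:=n/V\to\rho$. We always take $N$ large. Unless stated otherwise, $C$ is a constant that depends only on $g,d,\rho$ and may change from line to line. For instance, $k/C\le g(k)\le Ck$.

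\medskip\noindent\textbf{Stochastic model.}
The process $\eta(t)$ is the Markov chain on $\Omega=\{\eta\in\Z_{\ge0}^{\T_N}:\sum_x\eta_x=n\}$ with generator
\[
Lf(\eta)=N^2\sum_x\sum_{y\sim x}g(\eta_x)\,[f(\eta-e_x+e_y)-f(\eta)].
\]
It is the reaction network $S_x\to S_y$, $y\sim x$, with non-mass action kinetics of the kind considered in \cite{ACK}. We write $\mu_t$ for the distribution of $\eta(t)$. The \emph{empirical measure} of $\eta$ is the measure on $\T^d=\R^d/\Z^d$ with mass $\eta_x/V$ at $x/N$.

\medskip\noindent\textbf{Product-form distributions.}
For $c>0$ define a distribution on $\Z_{\ge0}$ by
\[
\nu_c(k)=\frac1{Z(c)}\,\frac{c^k}{g(1)\cdots g(k)}.
\]
Let $\sigma(r)$ be the value of $c$ for which the mean is $r$, and let $\chi(r)$ be the corresponding variance. The function $\sigma$ is smooth on $[0,\infty)$, with $\sigma(0)=0$, and by \cite[Section 5]{LSV}
\begin{equation}\label{eq:elliptic}
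1/C\le\sigma'(r)=\sigma(r)/\chi(r)\le C.
\end{equation}
For a vector $c=(c_x)$, let $\nu_c=\bigotimes_x\nu_{c_x}$ and $\Pi_c=\nu_c(\cdot\mid\Omega)$. All constant vectors give the same distribution $\Pi$, which is reversible for $L$. Thus $d_N(t)=\max_{\eta(0)\in\Omega}\|\mu_t-\Pi\|_{\TV}$.

The large deviation rate function of $\nu_{\sigma(\rho)}$ is
\[
I(r)=r\log\frac{\sigma(r)}{\sigma(\rho)}-\log\frac{Z(\sigma(r))}{Z(\sigma(\rho))}.
\]
It satisfies $I(\rho)=I'(\rho)=0$ and $I''=1/\chi$. We define $I_N$ in the same way with $\rho_N$ in place of $\rho$.

\medskip\noindent\textbf{Entropy and dissipation.}
For a distribution $\mu=f\Pi$, let $H(\mu)=H(\mu\,|\,\Pi)=\Ent_\Pi(f)$ be its relative entropy, and let $\D(\mu)=-\EE_\Pi[\sqrt fL\sqrt f]$. For configurations $\xi$ of $n-1$ particles put
\[
A_x\mu(\xi)=g(\xi_x+1)\,\mu(\xi+e_x).
\]
Since $A_x\Pi$ does not depend on $x$, we have
\begin{equation}\label{eq:D}
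\D(\mu)=N^2\sum_{\text{edges }\{x,y\}}\ \sum_\xi\Big(\sqrt{A_x\mu(\xi)}-\sqrt{A_y\mu(\xi)}\Big)^2.
\end{equation}
As for any reversible chain \cite{DSC},
\begin{equation}\label{eq:dH}
\frac d{dt}H(\mu_t)\le-4\D(\mu_t).
\end{equation}

\medskip\noindent\textbf{Deterministic model.}
Let $\M$ be the weakly compact set of nonnegative measures of mass $\rho$ on $\T^d$. A \emph{solution} of
\begin{equation}\label{eq:pde}
\partial_tu=\Delta\sigma(u)
\end{equation}
is a weakly continuous path $(u_t)_{t\ge0}$ in $\M$ that has a density for almost every $t$ and satisfies $u_t=u_0+\Delta\int_0^t\sigma(u_s)\,ds$ in the sense of distributions. Let $\varphi=(\varphi_1,\dots,\varphi_{2d})$ list the functions $\sqrt2\cos2\pi z_i$ and $\sqrt2\sin2\pi z_i$ on $\T^d$, and set
\[
\lambda=4\pi^2\sigma'(\rho),\qquad \gamma_N=4N^2\sin^2(\pi/N),\qquad\lambda_N=\gamma_N\sigma'(\rho_N).
\]
The discrete Laplacian $(\Delta_Nf)_x=N^2\sum_{y\sim x}(f_y-f_x)$ has spectral gap $\gamma_N$, with eigenfunctions $\varphi_j(x/N)$. Note that $\lambda_N\to\lambda$. The next lemma is proved in Appendix \ref{app:A}. Existence of solutions will follow from Proposition \ref{prop:hydro}.

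\begin{lemma}\label{lem:pde}
For each $u_0\in\M$, equation \eqref{eq:pde} has at most one solution. It is smooth for $t>0$ and tends to $\rho$ uniformly. The limit
\[
\psi[u_0]=\lim_{t\to\infty}e^{\lambda t}(u_t-\rho)
\]
exists in $L^2(\T^d)$ and lies in the span of the $\varphi_j$. It is nonzero for some $u_0$.
\end{lemma}

We will use three known results about the model.
\begin{enumerate}
\item[(K1)] \emph{Log-Sobolev inequality} \cite{DPP}. For the zero-range process in a cube of side $\ell$, with any number of particles and without the factor $N^2$, the entropy $\Ent(f)$ is at most $C\ell^2$ times the Dirichlet form of $\sqrt f$.
\item[(K2)] \emph{Local limit theorem} \cite[Chapter VII]{Petrov}. Let $S$ be a sum of $v$ independent variables with laws $\nu_{c_x}$, where the $c_x$ lie in a fixed compact subset of $(0,\infty)$, and let $s^2$ be its variance. Then $s\,P(S=k)=(2\pi)^{-1/2}e^{-(k-\EE S)^2/2s^2}+O(v^{-1/2})$, uniformly in $k$ and $(c_x)$.
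\item[(K3)] \emph{Entropy method} \cite{GPV}, \cite[Chapter 5]{KL}. Suppose $H(\mu_0\,|\,\nu_c)=O(V)$ for a fixed constant $c$. Then any limit in law of the empirical measure process almost surely has a density at almost every time, and satisfies \eqref{eq:pde} in the sense of distributions.
\end{enumerate}

\section{Motivation and results}\label{sec:results}

\subsection{An analogy with reaction network theory}

Following \cite{ASY}, we try $\nu_{c(t)}$ as a solution of the master equation $\partial_t\mu=L^*\mu$. Writing $c_x=\sigma(r_x)$, a direct computation gives
\[
\frac{L^*\nu_c}{\nu_c}=\sum_x\frac{(\Delta_Nc)_x}{c_x}\,g(\eta_x),\qquad
\frac{\partial_t\nu_c}{\nu_c}=\sum_x\frac{\dot c_x}{c_x}\,(\eta_x-r_x).
\]
If $r$ solves the deterministic equation $\dot r=\Delta_N\sigma(r)$, then
\begin{equation}\label{eq:ansatz}
\frac{(L^*-\partial_t)\nu_c}{\nu_c}=\sum_x\frac{(\Delta_Nc)_x}{c_x}\,h_{r_x}(\eta_x),
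\qquad h_r(k)=g(k)-\sigma(r)-\sigma'(r)(k-r).
\end{equation}
This is the counterpart of \cite[Lemma 3.2]{ASY}. As there, the terms of order zero and one have cancelled: under $\nu_{\sigma(r)}$, the remainder $h_r$ is orthogonal to all affine functions. If $g$ is linear then $h_r=0$, and the product form is exact.

Suppose the remainder could be ignored for nonlinear $g$ as well. At large times the distribution would be a product form with density close to $\rho+e^{-\lambda t}\psi$. Its entropy would be about $Ve^{-2\lambda t}\|\psi\|_2^2/(2\chi(\rho))$, which is of order one near
\[
t_N=\frac{\log V}{2\lambda_N}.
\]
This argument is only heuristic. To justify its conclusion we prove two estimates. Lemma \ref{lem:balance} says that the higher order terms in \eqref{eq:ansatz} nearly balance, so that the slowest modes evolve linearly. Lemma \ref{lem:lsi} implies that the entropy decays as fast as that of the product form. Since a product form minimizes entropy among distributions with the same mean modes, the two estimates together identify $\mu_t$.

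\subsection{Main results}

From here on $\chi$, without an argument, stands for $\chi(\rho)$.

\begin{theorem}\label{thm:main}
Let $g$ be admissible, $d\ge1$, and $\rho_N\to\rho>0$. Fix $\tau\in\R$ and put $T=t_N+\tau$.
\begin{enumerate}[(i)]
\item Suppose the empirical measure of $\eta(0)$ converges in probability to $u_0\in\M$. Let $\psi=\psi[u_0]$ and $c_x(t)=\exp\big(\chi^{-1}e^{-\lambda_Nt}\psi(x/N)\big)$. Then
\[
H(\mu_T\,|\,\Pi_{c(T)})\to0\qquad\text{and}\qquad
\|\mu_T-\Pi\|_{\TV}\to\erf\Big(\frac{\|\psi\|_2\,e^{-\lambda\tau}}{\sqrt{8\chi}}\Big).
\]
\item The constant $\Gamma=\sup_{u_0\in\M}\|\psi[u_0]\|_2$ is positive and finite, and
\[
d_N(t_N+\tau)\to\erf\Big(\frac{\Gamma e^{-\lambda\tau}}{\sqrt{8\chi}}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since $d_N$ is nonincreasing, \eqref{eq:cutoff} holds with $t_N\sim d\log N/(8\pi^2\sigma'(\rho))$. More precisely, for $\varepsilon\in(0,1)$ the first time at which $d_N\le\varepsilon$ is
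\[
t_N+\frac1\lambda\log\frac{\Gamma}{\sqrt{8\chi}\,\erf^{-1}(\varepsilon)}+o(1).
\]
The constant $\Gamma$ depends only on \eqref{eq:pde} and $\rho$. We do not have a closed formula for it when $g$ is nonlinear.\hfill$\triangle$
\end{remark}

The proof uses a partition of the torus into blocks. Given $1\le K\le N$, cut each coordinate circle into $K$ intervals of length $\lfloor N/K\rfloor$ or $\lceil N/K\rceil$. This produces $M=K^d$ blocks $B$, with volumes $v_B\ge2^{-d}V/M$. Let $m=(m_B)$ record the number of particles in each block, and let $\bar\mu$ be the law of $m$ under $\mu$. The chain rule for entropy reads
\[
H(\mu)=H(\bar\mu\,|\,\bar\Pi)+H_K(\mu),\qquad
H_K(\mu)=\sum_m\bar\mu(m)\,H\big(\mu(\cdot|m)\,\big|\,\Pi(\cdot|m)\big).
\]
Put $J=[\rho/3,3\rho]$ and $\delta=M^{-7}$, and define
\[
W(z)=\sum_Bv_BI_N(z_B/v_B),\qquad
\F_j=\{z\in\R^M:|z_B/v_B-\rho_N|\le j\delta\text{ for all }B\}.
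\]
We call $K$ \emph{moderate} if $K\ge K_0$ and $M\le V^{1/30}$, where $K_0=K_0(g,d,\rho)$ is a large constant. The following three lemmas are proved in Appendix \ref{app:B}. The first collects rough bounds.

\begin{lemma}\label{lem:rough}
The following hold for all distributions $\mu$ and $\mu_0$ on $\Omega$.
\begin{enumerate}[(a)]
\item $H_K(\mu)\le C\D(\mu)/K^2$.
\item $-\log\bar\Pi(m)\le CV\log(2K)$ for all $m$. If $M\le V^{1/30}$ and all $m_B/v_B$ lie in $J$, then $|\log\bar\Pi(m)+W(m)|\le CM\log V$.
\item For each $t>0$ there is a constant $C_t$ with $H(\mu_t)\le C_tV$.
\item There are constants $\beta\in(0,\lambda/2)$ and $t_0$ such that, for $t_0\le t\le2t_N$, the integer $K=\lceil e^{\beta t}\rceil$ is moderate and $\bar\mu_t(\F_1^c)\le V^{-3}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:lsi}
For every moderate $K$ and every $\mu$,
\[
H(\mu)\le\frac2{\lambda_N}\Big(1+\frac CK\Big)\D(\mu)+\frac CK+CV^2\bar\mu(\F_1^c).
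\]
\end{lemma}

\begin{lemma}\label{lem:balance}
Let $h=h_{\rho_N}$. For every moderate $K$, every $\mu$, and every $j$,
\[
\Big|\sum_x\varphi_j(x/N)\,\EE_\mu h(\eta_x)\Big|
\le C\Big(\frac{\sqrt{V\D(\mu)}}K+H(\mu)+M\log V+V\bar\mu(\F_1^c)\Big).
\]
\end{lemma}

We also need the behavior at fixed times, starting from arbitrary data. The entropy bound below is in the spirit of \cite{Kos}.

\begin{prop}\label{prop:hydro}
Suppose the empirical measure of $\eta(0)$ converges in probability to $u_0\in\M$. Then \eqref{eq:pde} has a solution $u$ starting from $u_0$, and for each $s$ the empirical measure of $\eta(s)$ converges in probability to $u_s$. For all large $s$,
\begin{equation}\label{eq:entlim}
\limsup_{N\to\infty}V^{-1}H(\mu_s)\le\int I(u_s).
\end{equation}
\end{prop}

\begin{proof}
We have $\sum_xg(\eta_x)\le CV$ on $\Omega$. Hence the integral of a smooth function against the empirical measure has bounded drift, and its martingale part has variance $O(1/V)$ on bounded intervals. The empirical measure processes are therefore tight, and their limits are continuous paths starting at $u_0$.

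For $c=\sigma(\rho)$ we have $-\log\nu_c(\Omega)=VI(\rho_N)+O(\log V)$ by (K2). So Lemma \ref{lem:rough}(c) allows us to apply (K3) from any positive time onward. Since $\sigma(u)\le Cu$, we may let that time tend to zero, and every limit is a solution. Uniqueness gives convergence in probability.

Take $s$ so large that $\rho/2\le u_t\le2\rho$ for $t\ge s-1$, and fix $a\in(0,1)$ and $K$. By \eqref{eq:dH}, Lemma \ref{lem:rough}(a), and the bound $H(\bar\mu\,|\,\bar\Pi)\le-\EE_\mu\log\bar\Pi(m)$,
\[
H(\mu_s)\le\frac1a\int_{s-a}^sH(\mu_t)\,dt
\le\frac{CH(\mu_{s-a})}{aK^2}-\frac1a\int_{s-a}^s\EE_{\mu_t}\log\bar\Pi(m)\,dt.
\]
The block densities converge in probability to the block averages of $u_t$. Lemma \ref{lem:rough}(b,c), bounded convergence, and the convexity of $I$ then give
\[
\limsup_NV^{-1}H(\mu_s)\le\frac{C}{aK^2}+\frac1a\int_{s-a}^s\int I(u_t)\,dt.
\]
Let $K\to\infty$ and then $a\to0$.
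\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof $C$ may depend on $\tau$, but not on the initial distribution. Write $H(t)=H(\mu_t)$ and $\D(t)=\D(\mu_t)$, and define vectors in $\R^{2d}$ by
\[
\Phi(\eta)=\frac1{\sqrt{\chi V}}\sum_x\varphi(x/N)\,\eta_x,\qquad
b=\frac{e^{-\lambda\tau}}{\sqrt\chi}\int\varphi\,\psi.
\]
Thus $|b|^2=e^{-2\lambda\tau}\|\psi\|_2^2/\chi$. At each time $t\in[t_0,T]$ we use the blocks given by $K=\lceil e^{\beta t}\rceil$.

\medskip\noindent\emph{Step 1: the entropy.}
By \eqref{eq:dH}, Lemma \ref{lem:lsi}, and Lemma \ref{lem:rough}(d),
\[
H'(t)\le-2\lambda_N(1-Ce^{-\beta t})H(t)+Ce^{-\beta t}.
\]
Gronwall's inequality gives, for $t_0\le s\le t\le T$,
\begin{equation}\label{eq:gronwall}
H(t)\le\exp(Ce^{-\beta s})\,e^{-2\lambda_N(t-s)}H(s)+Ce^{-\beta t}.
\end{equation}
Take $s=t_0$ and note that $Ve^{-2\lambda_Nt}\ge e^{-2\lambda_N\tau}$. With Lemma \ref{lem:rough}(c) and \eqref{eq:dH} we obtain
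\begin{equation}\label{eq:decay}
H(t)+\int_t^{t+1}\D(t')\,dt'\le CVe^{-2\lambda_Nt},\qquad t_0\le t\le T.
\end{equation}
Next take $t=T$ in \eqref{eq:gronwall}, with $s$ large and fixed. By \eqref{eq:entlim},
\[
\limsup_NH(T)\le\exp(Ce^{-\beta s})\,e^{-2\lambda\tau}e^{2\lambda s}\int I(u_s).
\]
Since $I(r)\sim(r-\rho)^2/(2\chi)$ near $\rho$, Lemma \ref{lem:pde} lets us send $s\to\infty$ and conclude that
\begin{equation}\label{eq:Hfinal}
\limsup_NH(T)\le|b|^2/2.
\end{equation}

\medskip\noindent\emph{Step 2: the slowest modes evolve linearly.}
We have $L\eta_x=(\Delta_Ng(\eta))_x$ and $\sum_x\varphi(x/N)=0$. Therefore
\[
L\Phi=-\lambda_N\Phi-\frac{\gamma_N}{\sqrt{\chi V}}\sum_x\varphi(x/N)\,h(\eta_x).
\]
Put $Y(t)=V^{-1/2}e^{\lambda_Nt}\EE_{\mu_t}\Phi$. By Lemma \ref{lem:balance} and Lemma \ref{lem:rough}(d),
\[
|Y'(t)|\le Ce^{\lambda_Nt}\Big(e^{-\beta t}\sqrt{\D(t)/V}+H(t)/V+V^{-3/4}\Big).
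\]
Integrate over $[s,T]$, using \eqref{eq:decay} and the Cauchy--Schwarz inequality on unit intervals. As $e^{\lambda_NT}\le C\sqrt V$, the result is
\[
|Y(T)-Y(s)|\le Ce^{-\beta s}+CV^{-1/4}.
\]
By Proposition \ref{prop:hydro}, $Y(s)\to\chi^{-1/2}e^{\lambda s}\int\varphi\,u_s$ as $N\to\infty$, and this tends to $e^{\lambda\tau}b$ as $s\to\infty$. Since $Y(T)=e^{\lambda_N\tau}\EE_{\mu_T}\Phi$, we have shown
\begin{equation}\label{eq:mean}
\EE_{\mu_T}\Phi\to b.
\end{equation}

\medskip\noindent\emph{Step 3: proof of (i).}
Fix $p\in\R^{2d}$. Let $\nu$ be the homogeneous product measure of density $\rho_N$, and let $\nu'$ be the product measure proportional to $e^{p\cdot\Phi}\nu$. The vectors $\varphi_j(\cdot/N)/\sqrt V$ are orthonormal and each has sum zero. Taylor expansion therefore gives $\log\EE_\nu e^{p\cdot\Phi}\to|p|^2/2$. It also shows that the number of particles under $\nu'$ has mean $n+O(1)$ and variance $(1+o(1))\chi V$. By (K2), $\nu'(\Omega)/\nu(\Omega)\to1$, and so
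\begin{equation}\label{eq:mgf}
\EE_\Pi e^{p\cdot\Phi}=\frac{\nu'(\Omega)}{\nu(\Omega)}\,\EE_\nu e^{p\cdot\Phi}\to e^{|p|^2/2}.
\end{equation}
The convergence is locally uniform in $p$, by convexity.

Now $\Pi_{c(T)}$ is proportional to $e^{b_N\cdot\Phi}\Pi$, where $b_N=e^{(\lambda-\lambda_N)\tau}b\to b$. Hence
\begin{equation}\label{eq:pyth}
0\le H(\mu_T\,|\,\Pi_{c(T)})=H(T)-b_N\cdot\EE_{\mu_T}\Phi+\log\EE_\Pi e^{b_N\cdot\Phi}=H(T)-\frac{|b|^2}2+o(1),
\end{equation}
by \eqref{eq:mean} and \eqref{eq:mgf}. This tends to zero by \eqref{eq:Hfinal}, and Pinsker's inequality gives $\|\mu_T-\Pi_{c(T)}\|_{\TV}\to0$. By \eqref{eq:mgf}, under $\Pi$ the vector $\Phi$ converges in law to a standard Gaussian vector $X$, with bounded exponential moments. Thus
\[
\|\Pi_{c(T)}-\Pi\|_{\TV}\to\tfrac12\EE\big|e^{b\cdot X-|b|^2/2}-1\big|=\erf(|b|/\sqrt8),
\]
which proves (i).

\medskip\noindent\emph{Step 4: proof of (ii).}
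Every $u_0\in\M$ is a limit of empirical measures of states in $\Omega$. Taking $\tau=0$ in \eqref{eq:decay} and \eqref{eq:pyth} gives $\|\psi[u_0]\|_2\le C$, so $\Gamma<\infty$. Lemma \ref{lem:pde} gives $\Gamma>0$. Applying (i) to each $u_0$ shows that $\liminf d_N(T)$ is at least the stated limit. For the reverse inequality, choose initial states that attain $d_N(T)$. Every subsequence has a further subsequence along which their empirical measures converge in $\M$, and the proof of (i) applies along it.
\end{proof}

\section{Examples}\label{sec:examples}

We first check the theorem in the exactly solvable case. We then give two nonlinear examples, and one showing that a growth condition on $g$ is needed.

\begin{example}
Let $g(k)=k$, so that the particles are independent and \eqref{eq:ansatz} vanishes. Then $\sigma(r)=\chi(r)=r$ and $\|\psi[u_0]\|_2^2=2\sum_{j=1}^d|\int e^{2\pi\mathrm iz_j}du_0|^2$. A point mass is the worst initial condition, $\Gamma^2=2d\rho^2$, and the profile is $\erf(\frac12\sqrt{d\rho}\,e^{-4\pi^2\tau})$.\hfill$\triangle$
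\end{example}

\begin{example}
Let $g(k)=k+1$ for $k\ge1$. Then $Z(c)=(e^c-1)/c$, and $\nu_c$ has mean $c/(1-e^{-c})-1$. At density $\rho=1/(e-1)$ we find $\sigma(\rho)=1$ and
\[
\sigma'(\rho)=\frac{(e-1)^2}{e(e-2)}\approx1.51,\qquad t_N\sim\frac{e(e-2)}{8\pi^2(e-1)^2}\,d\log N.
\]
The mean rate per particle is $\sigma(\rho)/\rho\approx1.72$. Replacing the system by independent particles with this rate would give the wrong mixing time already at leading order.\hfill$\triangle$
\end{example}

\begin{example}
Let $g(k)=k$ for even $k$ and $g(k)=k+2$ for odd $k$. This function is admissible with $k_0=3$, so Theorem \ref{thm:main} applies. Since $g(1)>g(2)$, the process has no order-preserving coupling.\hfill$\triangle$
\end{example}

\begin{example}
Let $g(k)=1$ for $k\ge1$, which violates Definition \ref{def:g}(ii), and place all particles at one site. This site loses particles at rate at most $2dN^2$. With high probability it still holds $n/2$ of them at time $n/(8dN^2)$, whereas its mean occupation under $\Pi$ is $\rho_N$. The mixing time is therefore at least of order $N^{d-2}$, and the conclusion of the theorem fails for $d\ge3$.\hfill$\triangle$
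\end{example}

\appendix

\section{Proof of Lemma \ref{lem:pde}}\label{app:A}

For uniqueness we compare potentials, following an idea of Pierre \cite{Pierre}. Let $U_0\in L^1(\T^d)$ have mean zero and satisfy $-\Delta U_0=u_0-\rho$. Put $U_t=U_0-\int_0^t\sigma(u_s)\,ds$. Then $-\Delta U_t=u_t-\rho$, the function $U_t$ decreases in $t$, and $\int U_t\ge-Ct$.

\medskip\noindent\emph{Smoothness.}
By \eqref{eq:elliptic} there is $a_1>0$ with $\sigma(r)\ge a_1r$, so $\partial_tU\le a_1\Delta U$. Let a superscript $\varepsilon$ denote spatial convolution with a nonnegative mollifier. Comparison with the heat equation gives $U_s^\varepsilon\le C_s$ for $s>0$, uniformly in $\varepsilon$. Hence $\|\nabla U_s^\varepsilon\|_2^2=\int U_s^\varepsilon(u_s^\varepsilon-\rho)$ is bounded uniformly in $\varepsilon$. Moreover,
\[
\frac12\frac d{dt}\|\nabla U_t^\varepsilon\|_2^2=-\int(u_t^\varepsilon-\rho)\,\sigma(u_t)^\varepsilon\le-a_1\|u_t^\varepsilon\|_2^2+C.
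\]
It follows that $u\in L^2([s,s']\times\T^d)$ whenever $0<s<s'$.

Two such solutions that agree at time $s$ agree afterwards, because
\[
\frac d{dt}\|u-\tilde u\|_{\dot H^{-1}}^2=-2\int(u-\tilde u)(\sigma(u)-\sigma(\tilde u))\le0.
\]
For almost every $s$ we have $u_s\in L^2$. The equation is uniformly parabolic and in divergence form, so from such data it has a square integrable solution that is smooth for $t>s$, by the De Giorgi--Nash--Moser and Schauder estimates \cite{LSU}. Therefore $u$ and $U$ are smooth for $t>0$.

\medskip\noindent\emph{Uniqueness.}
Let $U$ and $\tilde U$ come from two solutions with the same $u_0$, and fix $\varepsilon>0$. Since $\Delta\tilde U_s\le\rho$, we have $\tilde U_s\ge e^{r\Delta}\tilde U_s-r\rho$ for all $r>0$. As $s\to0$, $\tilde U_s\to U_0$ in $L^1$, so $e^{r\Delta}\tilde U_s$ converges uniformly to $e^{r\Delta}U_0\ge e^{r\Delta}U_\varepsilon$. Letting $r\to0$ and using the continuity of $U_\varepsilon$, we get
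\[
\liminf_{s\to0}\,\min_{\T^d}(\tilde U_s-U_\varepsilon)\ge0.
\]
Both potentials solve $\partial_tU=-\sigma(\rho-\Delta U)$. By the maximum principle, $\min(\tilde U_{s+t}-U_{\varepsilon+t})$ is nondecreasing in $t$. Thus $\tilde U_t\ge U_{\varepsilon+t}$ for $t>0$. Letting $\varepsilon\to0$ and exchanging the two solutions gives $U=\tilde U$.

\medskip\noindent\emph{Large times.}
After a shift in time we may assume $u_0$ is smooth. Put $y=u-\rho$ and $a=\|y_0\|_\infty$, and let constants depend on an upper bound for $a$. The parabolic Harnack inequality gives $\|y_t\|_\infty\le Cae^{-\kappa t}$ for some $\kappa>0$. By the Poincar\'e inequality,
\[
\frac d{dt}\|y\|_2^2=-2\int\sigma'(u)|\nabla y|^2\le-2(\lambda-Ce^{-\kappa t})\|y\|_2^2,
\]
so $\|y_t\|_2\le Cae^{-\lambda t}$. Consequently
\[
\frac d{dt}\Big(e^{\lambda t}\int\varphi_jy\Big)=-4\pi^2e^{\lambda t}\int\varphi_j\,[\sigma(u)-\sigma(\rho)-\sigma'(\rho)y]=O(a^2e^{-\lambda t}).
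\]
Hence $e^{\lambda t}\int\varphi_jy_t$ has a limit, which is within $Ca^2$ of $\int\varphi_jy_0$. For $j=1$ this limit is nonzero when $y_0$ is a small nonzero multiple of $\varphi_1$.

Let $y^\perp$ be the part of $y$ orthogonal to the $\varphi_j$, so that $\|\nabla y^\perp\|_2^2\ge8\pi^2\|y^\perp\|_2^2$. For large $t$, Young's inequality gives
\[
\frac d{dt}\|y^\perp\|_2^2=-2\sigma'(\rho)\|\nabla y^\perp\|_2^2-2\int(\sigma'(u)-\sigma'(\rho))\nabla y\cdot\nabla y^\perp
\le-3\lambda\|y^\perp\|_2^2+Ce^{-2(\lambda+\kappa)t}.
\]
Thus $e^{\lambda t}\|y_t^\perp\|_2\to0$.\qed

\section{Proofs of Lemmas \ref{lem:rough}, \ref{lem:lsi}, and \ref{lem:balance}}\label{app:B}

Let $p_v^r(k)$ be the probability that $v$ independent variables with law $\nu_{\sigma(r)}$ have sum $k$. A change of measure gives $p_v^{\rho_N}(k)=e^{-vI_N(k/v)}p_v^{k/v}(k)$, and hence
\begin{equation}\label{eq:coarse}
\bar\Pi(m)=\frac{e^{-W(m)}}{p_V^{\rho_N}(n)}\prod_Bp_{v_B}^{m_B/v_B}(m_B).
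\end{equation}
For moderate $K$ we have $VM^{-15}\ge\sqrt V$. Chernoff's bound and (K2) then give
\begin{equation}\label{eq:flat}
\bar\Pi(\F_1^c)\le C\sqrt V\sum_Be^{-\delta^2v_B/C}\le\exp(-VM^{-15}/C).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:rough}]
(a) Write $\mu=f\Pi$. Enlarge each block $B$ to a cube $Q_B$ of side $\lceil N/K\rceil$ with the same lowest corner. Each site lies in at most $2^d$ of these cubes. Under $\Pi(\cdot|m)$ the blocks are independent. Tensorization of entropy, followed by the chain rule, gives
\[
H_K(\mu)\le\sum_B\EE_\Pi\Ent(f\mid\eta_x,\ x\notin B)\le\sum_B\EE_\Pi\Ent(f\mid\eta_x,\ x\notin Q_B).
\]
Now apply (K1) in each $Q_B$.

(b) Since $k/C\le g(k)\le Ck$, the distribution $\Pi$ is at least $e^{-Cn}$ times the law of $n$ independent uniformly placed particles. Therefore $\bar\Pi(m)\ge e^{-Cn}\prod_B(v_B/V)^{m_B}\ge e^{-Cn}(2K)^{-dn}$. The second claim follows from \eqref{eq:coarse} and (K2).

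(c) Given $\varepsilon>0$, use (a) and (b) with $K=\min(N,\lceil C/\sqrt\varepsilon\,\rceil)$, noting that $H_K=0$ when $K=N$. This yields, for all $\mu$,
\[
\tfrac12H(\mu)\le\varepsilon\D(\mu)+R(\varepsilon),\qquad R(\varepsilon)=CV\log(2+1/\varepsilon).
\]
By \cite[Corollary 2.2.8]{Davies}, such a family of inequalities implies $\|e^{tL}\|_{2\to\infty}\le\exp(t^{-1}\int_0^tR)$. By symmetry the same bound holds from $L^1(\Pi)$ to $L^2(\Pi)$. So $f_t=\mu_t/\Pi$ satisfies $\|f_t\|_\infty\le e^{C_tV}$, which proves (c).

(d) Part (a) with $K=1$ is a log-Sobolev inequality on $\Omega$. It implies hypercontractivity \cite{DSC}: there is a constant $\alpha>0$ such that $\|f_{1+t}\|_2\le\|f_1\|_p$ for $p=1+e^{-\alpha t}$. Since $\|f_1\|_p^p\le\|f_1\|_\infty^{p-1}$, we get $\log\|f_t\|_2\le CVe^{-\alpha t}$ for $t\ge1$.

Put $\beta=\min(\alpha,\lambda)/(60d)$. For $t_0\le t\le2t_N$ with $t_0$ large, $K$ is moderate and $M^{15}\le Ce^{\alpha t/4}$. By the Cauchy--Schwarz inequality and \eqref{eq:flat},
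\[
\bar\mu_t(\F_1^c)\le\exp\big(CVe^{-\alpha t}-VM^{-15}/C\big).
\]
After increasing $t_0$, this is at most $\exp(-\sqrt V/C)\le V^{-3}$.
\end{proof}

For the remaining proofs $K$ is moderate. We take $K_0$ so large that all densities in $\F_5$ lie in $J$, and that $v_B^{-1/2}\le\delta$ and $\delta v_B\ge10M^2$. We need one estimate inside the blocks.

\begin{lemma}\label{lem:block}
Let $m\in\F_5$, and let $F$ be $g$ or $h$. Then
\begin{equation}\label{eq:ensembles}
|\EE_\Pi[g(\eta_x)|m]-\sigma(m_B/v_B)|\le C/v_B\qquad\text{for }x\in B.
\end{equation}
Moreover, for every $\mu$ and every $\theta\in[-1,1]^{\T_N}$,
\begin{equation}\label{eq:transport}
\sum_x\theta_x\big(\EE_\mu[F(\eta_x)|m]-\EE_\Pi[F(\eta_x)|m]\big)\le H\big(\mu(\cdot|m)\,\big|\,\Pi(\cdot|m)\big)+C\sum_x\theta_x^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix a block and write $v=v_B$, $k=m_B$, $r=k/v$. We have $\EE_\Pi[g(\eta_x)|m]=\sigma(r)p_v^r(k-1)/p_v^r(k)$. Let $\phi$ be the characteristic function of $\nu_{\sigma(r)}$ after centering. On $[-\pi,\pi]$ it satisfies $|\phi(y)|\le e^{-y^2/C}$ and $|\operatorname{Im}\phi(y)|\le C|y|^3$. Therefore
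\[
|p_v^r(k-1)-p_v^r(k)|=\frac1{2\pi}\Big|\int_{-\pi}^\pi\operatorname{Re}\big[(e^{\mathrm iy}-1)\phi(y)^v\big]dy\Big|
\le C\int(y^2+vy^4)e^{-vy^2/C}dy\le Cv^{-3/2}.
\]
Together with (K2), this proves \eqref{eq:ensembles}.

For \eqref{eq:transport}, write $\EE$ for $\EE_\Pi[\,\cdot\,|m]$ and put $X_\theta=\sum_x\theta_x(F(\eta_x)-\EE F(\eta_x))$. By the entropy inequality and the independence of the blocks, it suffices to show $\log\EE e^{X_\theta}\le C|\theta|^2$ for $\theta$ supported in $B$. Here $|\theta|$ is the Euclidean norm.

Split $B$ into two parts with at most $2v/3$ sites each. By (K2), the marginal on either part has density at most $C$ with respect to the product of copies of $\nu_{\sigma(r)}$. Under $\nu_{\sigma(r)}$ the function $F$ has all exponential moments, uniformly for $r\in J$. Let $\tilde F$ be its mean. The Cauchy--Schwarz inequality gives
\[
\EE\exp\sum_x\theta_x(F(\eta_x)-\tilde F)\le Ce^{C|\theta|^2}.
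\]
Jensen's inequality with $\theta\equiv\pm v^{-1/2}$ shows that $|\EE F(\eta_x)-\tilde F|\le Cv^{-1/2}$. Hence $\EE e^{X_\theta}\le Ce^{C|\theta|^2}$, which is enough when $|\theta|\ge1$. When $0<|\theta|<1$, apply this bound to $\pm\theta/|\theta|$. The centered variable $X'=X_\theta/|\theta|$ then satisfies $\EE e^{|X'|}\le C$, and so $\EE e^{X_\theta}\le1+|\theta|^2\EE e^{|X'|}\le e^{C|\theta|^2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lsi}]
Order the blocks, put $w=\sqrt{\bar\mu/\bar\Pi}$, and define
\[
\E=\frac1V\sum_{B<B'}v_Bv_{B'}\sum_{m\in\F_3}\bar\Pi(m)\,\big(w(m-e_B+e_{B'})-w(m)\big)^2.
\]
We will show that
\begin{align}
\E&\le\frac{1+C/K}{\gamma_N\sigma(\rho_N)}\,\D(\mu),\label{eq:claim1}\\
H(\bar\mu\,|\,\bar\Pi)&\le2\chi(\rho_N)(1+C/M)\,\E+C/M+CV^2\bar\mu(\F_1^c).\label{eq:claim2}
\end{align}
Since $\lambda_N=\gamma_N\sigma(\rho_N)/\chi(\rho_N)$, these two bounds and Lemma \ref{lem:rough}(a) prove the lemma.

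\medskip\noindent\emph{Proof of \eqref{eq:claim1}.}
Let $l$ range over the integer points of $\F_4$ with sum $n-1$. For an array $y=(y_x(l))$ define the seminorm
\[
\|y\|_*^2=\sum_l\sum_x\Big(y_x(l)-\frac1V\sum_{x'}y_{x'}(l)\Big)^2\le\sum_l\sum_xy_x(l)^2.
\]
Let $q_x(l)$ be the sum of $A_x\mu(\xi)$ over all $\xi$ with block counts $l$. Let $a(l)$ be the corresponding sum for $\Pi$, which does not depend on $x$. For $x\in B$,
\[
q_x(l)=\bar\mu(l+e_B)\,\EE_\mu[g(\eta_x)|l+e_B],\qquad a(l)=\bar\Pi(l+e_B)\,\EE_\Pi[g(\eta_x)|l+e_B].
\]
We compare $q$ with
\[
\tilde q_x(l)=\bar\mu(l+e_B)\,\EE_\Pi[g(\eta_x)|l+e_B]=a(l)\,w(l+e_B)^2.
\]

First, the triangle inequality in $\ell^2$ shows that $(\sqrt{q_x(l)}-\sqrt{q_y(l)})^2$ is at most the sum of $(\sqrt{A_x\mu(\xi)}-\sqrt{A_y\mu(\xi)})^2$ over those $\xi$. The Poincar\'e inequality for $\Delta_N$ and \eqref{eq:D} now give
\begin{equation}\label{eq:q}
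\|\sqrt q\|_*^2\le\D(\mu)/\gamma_N.
\end{equation}

Second, fix $m\in\F_5$, and write $s_x=\EE_\mu[g(\eta_x)|m]^{1/2}$ and $\tilde s_x=\EE_\Pi[g(\eta_x)|m]^{1/2}$. By \eqref{eq:ensembles}, $\tilde s_x\ge1/C$. Apply \eqref{eq:transport} with $F=g$ and $\theta_x=\varepsilon_0(s_x-\tilde s_x)/(s_x+\tilde s_x)$. The left side is $\varepsilon_0\sum_x(s_x-\tilde s_x)^2$, and the last term is at most half of this if $\varepsilon_0$ is a small constant. Averaging over $m$ and using Lemma \ref{lem:rough}(a), we find
\begin{equation}\label{eq:qq}
\|\sqrt q-\sqrt{\tilde q}\|_*^2\le CH_K(\mu)\le C\D(\mu)/K^2.
\end{equation}

Third, $\tilde q_x(l)$ is constant on blocks, and \eqref{eq:ensembles} gives $a(l)\ge(1-C\delta)\sigma(\rho_N)\bar\Pi(l+e_B)$. Thus
\[
\|\sqrt{\tilde q}\|_*^2=\frac1V\sum_{B<B'}v_Bv_{B'}\sum_la(l)\big(w(l+e_{B'})-w(l+e_B)\big)^2\ge(1-C\delta)\,\sigma(\rho_N)\,\E.
\]
Combining this with \eqref{eq:q} and \eqref{eq:qq} proves \eqref{eq:claim1}.

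\medskip\noindent\emph{Proof of \eqref{eq:claim2}.}
We interpolate $w$ and apply a continuous log-Sobolev inequality. The integer vectors with sum zero form a lattice with basis $e_B-e_{B_1}$, $B\ne B_1$. Normalize Lebesgue measure on its span so that the cell spanned by this basis has volume one. Let $\kappa$ be the density of
\[
\zeta_0+\sum_{B<B'}\zeta_{BB'}(e_{B'}-e_B),
\]
where $\zeta_0$ is uniform on the cell, the $\zeta_{BB'}$ are uniform on $[0,1]$, and all are independent. For $e=e_{B'}-e_B$, let $\kappa_e$ be the density obtained by omitting the corresponding term. These densities are supported in $\{|z|_1\le2M^2\}$, and their lattice translates sum to one almost everywhere. Also $\partial_e\kappa=\kappa_e-\kappa_e(\cdot-e)$.

Let $\omega$ be the probability density proportional to $e^{-W}$ on the convex set $G=\F_2\cap\{\sum_Bz_B=n\}$. By \eqref{eq:coarse} and (K2), there is a number $Z_0$ such that $\bar\Pi(m)=(1+O(M\delta))e^{-W(m)}/Z_0$ on $\F_3$. The partial derivatives of $W$ are $O(\delta)$ there. Hence $\bar\Pi(m)=(1+O(M^2\delta))e^{-W(z)}/Z_0$ whenever $z\in G$ and $|z-m|_1\le10M^2$. Multiply by $\kappa(z-m)$, sum over $m$, and integrate over $G$. The left side lies between $\bar\Pi(\F_1)$ and $1$, so \eqref{eq:flat} identifies $Z_0$, and we obtain
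\begin{equation}\label{eq:compare}
\omega(z)=(1+O(1/M))\,\bar\Pi(m)\qquad\text{for }z\in G,\ |z-m|_1\le10M^2.
\end{equation}

Draw $z$ from $\omega$, and then draw $m$ with probability $\kappa(z-m)$. Write $\EE$ for expectation over this pair. By \eqref{eq:compare}, the law of $m$ is supported in $\F_3$, is at most $(1+C/M)\bar\Pi$, and is at least $(1-C/M)\bar\Pi$ on $\F_1$. Define the Lipschitz function $\tilde w(z)=\EE[w(m)|z]=\sum_m\kappa(z-m)w(m)$. Then
\[
\partial_e\tilde w(z)=\sum_m\kappa_e(z-m-e)\,(w(m+e)-w(m)).
\]
On $G$, the Hessian of $W$ is at least $((1+C\delta)\chi(\rho_N))^{-1}$ times the metric $\sum_Bdz_B^2/v_B$. For this metric on the hyperplane, the squared length of the gradient is
\[
|\nabla\tilde w|^2=\frac1V\sum_{B<B'}v_Bv_{B'}(\partial_{e_{B'}-e_B}\tilde w)^2.
\]
A density $e^{-W}$ on a convex set with $\operatorname{Hess}W\ge1/s$ satisfies $\Ent(f^2)\le2s\,\EE|\nabla f|^2$ \cite{BE,BL}. Using Jensen's inequality and \eqref{eq:compare} to bound the gradient, we get
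\begin{equation}\label{eq:BE}
\Ent_\omega(\tilde w^2)\le2\chi(\rho_N)(1+C/M)\,\E.
\end{equation}

Next we bound the interpolation error. Let $m'$ be a conditionally independent copy of $m$ given $z$. The pair $(m,m')$ takes the value $(m,m+j)$ with probability at most $2\bar\Pi(m)\int\kappa(y)\kappa(y-j)\,dy$. These integrals sum to one over $j$, and vanish unless $j$ is a sum of at most $2M^2$ steps $\pm(e_{B'}-e_B)$. Fix one such path for each $j$. By \eqref{eq:compare}, $\bar\Pi$ changes by a bounded factor along it. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:interp}
\EE(w(m)-\tilde w(z))^2=\tfrac12\EE(w(m)-w(m'))^2
\le CM^4\max_e\sum_{m\in\F_3}\bar\Pi(m)(w(m+e)-w(m))^2\le\frac{CM^6}V\E.
\end{equation}

Put $\Psi(y)=y^2\log y^2-y^2+1\ge0$, so that $H(\bar\mu\,|\,\bar\Pi)=\sum_m\bar\Pi(m)\Psi(w(m))$. For $y_0\ge1$, the function $\sqrt\Psi$ is Lipschitz on $[0,y_0]$ with constant $C\sqrt{1+\log y_0}$. On $\F_3$ we have $w^2\le1/\bar\Pi\le e^{C\delta^2V}$, by Lemma \ref{lem:rough}(b) and the inequality $M\log V\le\delta^2V$. The same bound holds for $\tilde w^2$. Therefore
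\[
\Psi(w(m))\le(1+\delta)\Psi(\tilde w(z))+C\delta V\,(w(m)-\tilde w(z))^2.
\]
Taking expectations, and using \eqref{eq:interp} and $\delta M^6=1/M$, yields
\begin{equation}\label{eq:inside}
\sum_{m\in\F_1}\bar\Pi(m)\Psi(w(m))\le(1+C/M)\,\EE\Psi(\tilde w)+C\E/M.
\end{equation}
Now $\EE\Psi(\tilde w)=\Ent_\omega(\tilde w^2)+\Psi(\sqrt s)$, where $s=\EE\tilde w^2=\EE w^2-\EE(w-\tilde w)^2\le2$. The bounds on the law of $m$ give
\begin{equation}\label{eq:mass}
\Psi(\sqrt s)\le|s-1|\le C/M+\bar\mu(\F_1^c)+CM^6\E/V.
\end{equation}
Finally, by Lemma \ref{lem:rough}(b) and \eqref{eq:flat},
\[
\sum_{m\notin\F_1}\bar\Pi(m)\Psi(w(m))\le CV\log(2K)\,\bar\mu(\F_1^c)+\bar\Pi(\F_1^c)\le CV^2\bar\mu(\F_1^c)+1/M.
\]
Adding this to \eqref{eq:inside}, and inserting \eqref{eq:BE} and \eqref{eq:mass}, proves \eqref{eq:claim2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:balance}]
Since $\sum_x|h(\eta_x)|\le CV$ on $\Omega$, the event $m\notin\F_1$ contributes at most $CV\bar\mu(\F_1^c)$. For $m\in\F_1$, apply \eqref{eq:transport} with $F=h$ and $\theta_x=\pm y\,\varphi_j(x/N)/\sqrt2$, where $0<y\le1$. Average over $m$ and optimize over $y$. This shows that replacing $\EE_\mu[h(\eta_x)|m]$ by $\EE_\Pi[h(\eta_x)|m]$ changes the sum by at most
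\[
C\inf_{0<y\le1}\big(H_K(\mu)/y+yV\big)\le C\big(\sqrt{VH_K(\mu)}+H_K(\mu)\big)\le C\big(\sqrt{V\D(\mu)}/K+H(\mu)\big).
\]

It remains to use the cancellation of the terms of order zero and one in $h$. For $x\in B$ and $r=m_B/v_B$, \eqref{eq:ensembles} gives
\[
|\EE_\Pi[h(\eta_x)|m]|\le\frac C{v_B}+|\sigma(r)-\sigma(\rho_N)-\sigma'(\rho_N)(r-\rho_N)|\le\frac C{v_B}+CI_N(r).
\]
The sum over $x$ is at most $C(M+W(m))$. The vector $m$ takes at most $(n+1)^M$ values, so its Shannon entropy is at most $CM\log V$. By Lemma \ref{lem:rough}(b),
\[
\sum_{m\in\F_1}\bar\mu(m)W(m)\le-\EE_\mu\log\bar\Pi(m)+CM\log V\le H(\mu)+CM\log V.\qedhere
\]
\end{proof}

\end{document}
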